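# Proof of Quantum Diffusion and Ohm's Law from Geometric Randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recent numerics indicate that a quantum particle diffuses on a layered graph whose only disorder lies in its wiring. We prove this for every fixed connectivity $2K\ge4$. On a ring of layers with $L_y$ sites each, diffusion holds at all times $1\ll t\le L_y^2/(\ln L_y)^{C}$, within logarithms of the time at which localisation is expected to stop it. The diffusion constant at energy $E$ is exactly $\frac{K}{K-1}\sqrt{4(2K-1)-E^2}$, and the wavepacket is a mixture of Gaussians. For $K=2$ the mean diffusion constant is $5.4677$, which explains the reported value $5.46$. We also prove Ohm's law with a polylogarithmic additive error, and show that almost all eigenstates extend over at least $L_y/(\ln L_y)^C$ layers, or around the whole ring if it is shorter.

***Introduction:*** Derivations of diffusion from unitary dynamics usually draw their randomness from the matrix elements of the Hamiltonian. Saha, Dhar and Roy [1] proposed that random connectivity is enough. On the random locally tree-like layered (RLTL) graphs of Ref. [2], with all hoppings equal, they observed level repulsion, a finite conductivity and diffusive spreading. Their evidence for diffusion is numerical. Chaos on other random geometries was reported in Ref. [3].

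Two bodies of rigorous work come close. For random band matrices of width $W$, Erdős and Knowles [4] proved convergence to a Gaussian mixture for $t\ll W^{1/3}$, and Yau and Yin [5] reached the optimal scale up to $W^\varepsilon$. There each site has a diverging number of random couplings. At fixed degree, local laws are known for random regular graphs [6] and for lifts of a *fixed* graph [7], down to a resolution of about the inverse fibre size. Quantum ergodicity is known for expanders [8]. These fixed-degree settings have no long direction along which to diffuse.

In this Letter we treat fixed degree and a long direction together, at energy resolution down to $(\ln L_y)^C/L_y^2$. To our knowledge no proof of diffusion on these graphs was previously available.

***Main results:*** We establish diffusion with an exact profile, Ohm's law with an exact conductivity, and delocalisation of almost all eigenstates. At the fixed aspect ratio $L_y/L_x$ studied in Ref. [1], diffusion is proved up to $t=L_x^2/(\ln L_x)^C$. Apart from logarithms, this is the whole window before saturation.

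The proof attaches a tree to every missing bond, as in Refs. [6,7], and replaces the trees by true bonds one at a time. The scattering matrix then evolves almost as a martingale, a discrete analogue of the characteristic flow of random matrix theory [9]. Blocks are composed in series, as in the theory of disordered wires [10], and the familiar sum rule for dwell times fixes the time scale. We state the theorems next and prove them in the End Matter (EM).

***Model:*** There are $L_x$ layers of $L_y$ sites, with

$$H=\sum_x\hat\Psi^\dagger_{x+1}T^{(x,x+1)}\hat\Psi_x+\text{h.c.}\tag{1}$$

The links $T^{(x,x+1)}$ are independent and uniform among $0/1$ matrices with $K\ge2$ ones in each row and column. The layers form a ring, except in Theorem 2. Throughout, $K$ is fixed, $L_y\to\infty$ and $L_x\le L_y^3$. With $q=2K-1$, define for $|E|<2\sqrt q$

$$v(E)=\sqrt{4q-E^2},\qquad \rho(E)=\frac{Kv(E)}{\pi(4K^2-E^2)},\qquad D(E)=\frac{K\,v(E)}{K-1}.\tag{2}$$

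Here $\rho$ is the Kesten–McKay density [11]. Below, $C_0$ is a sufficiently large absolute constant, and an overline denotes the average over graphs.

***Wavepacket dynamics:*** For a given graph, start the particle on a uniformly chosen site. Let $\Pi(x,t)$ be the probability that it has moved by $x$ layers at time $t$. By symmetry, $\overline\Pi$ is also the mean profile from any fixed site.

**Theorem 1.** *Let $t\to\infty$ with $t\le L_y^2/(\ln L_y)^{C_0}$. Let $k\in(2\pi/L_x)\mathbb Z$ satisfy $k^2t\to\kappa^2<\infty$. Then, in probability,*

$$\sum_xe^{ikx}\,\Pi(x,t)\longrightarrow\int dE\,\rho(E)\,e^{-D(E)\kappa^2/2}.\tag{3}$$

For $t\ll L_x^2$ this says that, weakly on the scale $\sqrt t$,

$$\Pi(x,t)\simeq\int dE\,\rho(E)\,\frac{e^{-x^2/2D(E)t}}{\sqrt{2\pi D(E)t}}.\tag{4}$$

One can read $D(E)$ as the tree velocity $v(E)$ times the variance per step of a non-backtracking walk. For $K=2$,

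$$\int\rho D\,dE=\frac4\pi\left[4\sqrt3-2\ln(2+\sqrt3)\right]\approx5.4677,\tag{5}$$

in agreement with $D\approx5.46$ in Ref. [1]. Since $\int\rho D^2dE=32$, the kurtosis of (4) is about $3.21$. The single Gaussian of Ref. [1] is therefore a good approximation but is not exact.

The theorem concerns the distribution rather than its second moment. The Bloch waves of Ref. [1] have weight only $1/L_y$, yet they contribute $2K^2t^2/L_y$ to that moment until they circle the ring.

***Conductance:*** Take an open chain and replace each missing bond at its ends by an infinite $q$-ary tree. Let $G(E)$ be the Landauer transmission between the two sets of trees. (Ref. [1] uses one-dimensional leads instead.)

**Theorem 2.** *For fixed $0<|E|<2\sqrt q$ and large $L_y$,*

$$\overline{\left|G(E)-\frac{4q-E^2}{4K^2-E^2}\,\frac{K^2L_y}{(K-1)L_x+K}\right|}\le(\ln L_y)^{C_0}.\tag{6}$$

Ohm's law thus holds for $1\ll L_x\ll L_y/(\ln L_y)^{C_0}$, with the Einstein conductivity $\pi\rho(E)D(E)$.

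***Eigenstates:*** Let $\{\psi_\alpha\}$ be any orthonormal eigenbasis on the ring.

**Theorem 3.** *Let $k\in(2\pi/L_x)\mathbb Z$, with $k\to0$ and $|k|\ge(\ln L_y)^{C_0}/L_y$. Then, in probability,*

$$\frac1{L_xL_y}\sum_\alpha\left|\langle\psi_\alpha|e^{ikx}|\psi_\alpha\rangle\right|^2\longrightarrow0.\tag{7}$$

Only a vanishing fraction of states can therefore be confined to $o(1/|k|)$ consecutive layers. If $1\ll L_x\le L_y/(\ln L_y)^{C_0}$, every fixed nonzero harmonic is allowed, and almost all states are equidistributed around the ring.

***Outlook:*** Random wiring at fixed degree produces diffusion until the conductance across a diffusion length has fallen to a power of $\ln L_y$. Localisation is expected when that conductance reaches order one, but we do not prove this. We also do not prove Wigner–Dyson statistics, or the control of every eigenvector that is available for band matrices [5]. Finite propagation speed extends Theorem 1 to open ends when $t=o(L_x)$. Reflecting ends at later times remain to be treated.

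## End Matter

### Leads and flux forms

Write $N=L_y$, $\lambda=\ln N$ and $z=E+i\eta$. The energy lies in a fixed compact set $I\subset\{0<|E|<2\sqrt q\}$, $0<\eta\le\eta_0(I)$, and $N$ is large. Constants $C,c>0$ depend only on $K$ and $I$. The symbol $\lambda^*$ is a power of $\lambda$ with an absolute exponent, which may change between lines. "W.o.p." means with probability at least $1-e^{-c\lambda^2}$, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

Let $m$ solve $qm^2+zm+1=0$ with $\operatorname{Im}m>0$. Then $1-q|m|^2=\eta|m|^2/\operatorname{Im}m$. As $\eta\to0$,

$$m\to\frac{-E+iv}{2q},\qquad|1-m^2|^2\to\frac{4K^2-E^2}{q^2}.$$

Give each site $K$ left and $K$ right half-edges. A *block* is a set of consecutive layers in which some half-edges are joined into edges. Every other half-edge is *open* and carries a $q$-ary tree. A block is *complete* if only the sets $\mathsf L,\mathsf R$ at its two ends are open.

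Let $H_0$ be the adjacency matrix of the block, and let the diagonal matrix $\mathcal O$ count open half-edges. Then $\mathcal G=(H_0-z-m\mathcal O)^{-1}$ is a compression of a self-adjoint resolvent, so at each site $r$

$$\int_{\mathbb R}\operatorname{Im}\mathcal G_{rr}\,dE=\pi.\tag{8}$$

Take as indices the open half-edges and the sites. Put $\Gamma e_a=\delta_r$ for a half-edge $a$ at $r$, and $\Gamma e_r=(\eta/\operatorname{Im}m)^{1/2}\delta_r$. Define the symmetric matrix

$$Y=(1-m^2)\Gamma^{\mathsf T}\mathcal G\Gamma-m .$$

The identity $\operatorname{Im}\mathcal G=(\operatorname{Im}m)\,\mathcal G^*\Gamma\Gamma^{\mathsf T}\mathcal G$ gives, with $\beta=(1-|m|^2)/\operatorname{Im}m$,

$$Y^*Y=1+\beta\operatorname{Im}Y,\qquad\text{hence }\|Y\|\le C,\tag{9}$$

$$\sum_r\sum_{j\ne r}|Y_{jr}|^2\le\frac{|1-m^2|^2\eta}{(\operatorname{Im}m)^2}\operatorname{Tr}\operatorname{Im}\mathcal G.\tag{10}$$

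Distinct open half-edges $j,a$ at one site satisfy

$$Y_{ja}=Y_{aa}+m.\tag{11}$$

At an isolated site $r$, $Y_{aa}=0$ and $|Y_{ra}|^2=1-q|m|^2$.

Joining a set $J$ of half-edges according to a pairing matrix $\Sigma$ adds $\Gamma_J(m+\Sigma)\Gamma_J^{\mathsf T}$ to $\mathcal G^{-1}$. By Woodbury's formula, the new $Y$ is the restriction to the surviving indices of

$$Y^+=Y-Y_{\cdot J}MY_{J\cdot},\qquad M=(\Sigma+Y_{JJ})^{-1}.\tag{12}$$

For real diagonal weights $h,h',g$, define the *flux form*

$$Z=Y^*hY-h'-\beta\operatorname{Im}(gY).$$

By (9), $\|Z\|$ is at most $C$ times the range of the weights, and

$$Z_{jj}=\sum_{j'}(h_{j'}-g_j)|Y_{j'j}|^2+g_j-h'_j.\tag{13}$$

Call the weights *compatible* on a pair $a,b$ if $h'_a=h_b$, $h'_b=h_a$ and $g_a=g_b$. Let $R=1-\iota_JMY_{J\cdot}$, where $\iota_J$ is the inclusion of $J$. If $\phi_0$ vanishes on $J$, then $\phi=R\phi_0$ obeys $(Y\phi)_J=-\Sigma\phi_J$. Compatible pairs therefore cancel in $\langle\phi,Z\phi\rangle$, and the new $Z$ is the restriction of $Z^+=R^*ZR$.

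We will repeatedly use the *rank bound*. Joining $p$ pairs changes $Y$ and $Z$ on the surviving indices by matrices of rank $O(p)$. If $\|Z\|\le1$ throughout, traces with bounded weights and sums of squared diagonal entries therefore change by $O(p)$.

### Building a link edge by edge

Reveal the edges of one link in uniformly random order. Let $A,B$ be the unrevealed half-edges on its two sides, with $|A|=|B|=n$.

Any completion containing $ab$ can be switched with at least $n-2K^2$ other unrevealed edges $a'b'$, giving $ab'$ and $a'b$, without creating a double edge. This map is injective. So $a$ is paired with $b$ with conditional probability at most $1/(n-2K^2)$, and the next pair $J=\{a,b\}$ is within total variation $C/n$ of uniform on $A\times B$.

All increments below are bounded. We may thus compute one-step expectations $\mathbb E$ with the uniform law, at a cost $O(1/n)$. For bounded $\|P\|$ and bounded entries $\alpha_a,\alpha'_b$,

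$$\mathbb E|P_{ab}|^2=O(1/n),\qquad\mathbb E\,\alpha_aP_{ab}\alpha'_b=O(1/n).\tag{14}$$

Join the revealed pair if $|Y_{ab}|\le\frac14$ and $|Y_{aa}Y_{bb}|\le\frac14$. Otherwise *postpone* it: keep its trees and set $M=0$. Either way $a,b$ leave $A,B$. With $\varepsilon=|Y_{aa}|+|Y_{bb}|+|Y_{ab}|$, both cases give

$$M=\Sigma-\Sigma Y_{JJ}\Sigma+O(\varepsilon^2),\qquad M_{aa}=-Y_{bb}\left[1+O(|Y_{aa}|+|Y_{ab}|)\right],\tag{15}$$

and similarly for $M_{bb}$.

For an index set $S$, put $U_S=\sum_{j\in S}Y_{jj}$ and $V_S=\sum_{j\in S}|Y_{jj}|^2$. Let $\mathcal V=1+V_A+V_B$, so that $\mathbb E\varepsilon^2\le C\mathcal V/n$. Define

$$(\mathcal KX)_S=-\mathbb 1_{S\in\{A,B\}}X_S+\kappa_{SA}X_B+\kappa_{SB}X_A .$$

Here $\kappa_{SA}$ is $n^{-1}\sum_{j\in S,a\in A}$ of $Y_{ja}^2$, $|Y_{ja}|^4$ or $|Y_{ja}|^2$, for $\mathcal K^U$, $\mathcal K^V$ or $\mathcal K^Z$ respectively. The coefficient $\kappa_{SB}$ is defined in the same way.

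**Lemma 1.** *Suppose $\mathcal V+|U_A|+|U_B|\le\Xi$. Let $S$ be $A$, $B$ or a fixed set of other indices. Then*

$$n\,\mathbb E\Delta U_S=(\mathcal K^UU)_S+O(\mathcal V),\tag{16}$$

$$n\,\mathbb E\Delta V_S=(\mathcal K^VV)_S+O\left(\sqrt\Xi+\Xi\sqrt{(\Xi+V_S)/n}\right).\tag{17}$$

*Both increments are bounded and have mean and second moment $O(\Xi/n)$.*

*Proof.* For bounded $\|Q\|$, (14) and (15) give $|\operatorname{Tr}MQ_{JJ}|\le C(\varepsilon+|Q_{ab}|+|Q_{ba}|)$ and

$$\mathbb E\operatorname{Tr}MQ_{JJ}=-n^{-2}\left(U_B\operatorname{Tr}_AQ+U_A\operatorname{Tr}_BQ\right)+O(\mathcal V/n).\tag{18}$$

Take $Q=Y_{\cdot S}Y_{S\cdot}$. When $S=A$ we also remove the entry $Y^+_{aa}=Y_{aa}+O(\varepsilon^2)$, and similarly for $B$. This proves (16).

For (17), write

$$\delta_j=Y^+_{jj}-Y_{jj}=-\left(M_{aa}Y_{ja}^2+M_{bb}Y_{jb}^2+2M_{ab}Y_{ja}Y_{jb}\right).$$

Since $\mathbb E\sum_j|Y_{ja}Y_{jb}|^2=O(1/n)$, (15) and Cauchy–Schwarz give

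$$n\,\mathbb E\sum_{j\in S}|\delta_j|^2=\kappa^V_{SA}V_B+\kappa^V_{SB}V_A+O\left(\sqrt\Xi+\Xi^{3/2}n^{-1/2}\right).$$

The term linear in $\delta_j$ is $-2\operatorname{Re}\operatorname{Tr}MQ_{JJ}$, with $Q=Y_{\cdot S}\operatorname{diag}(Y_{jj}^*)Y_{S\cdot}$ and $\|Q\|_2^2\le CV_S$. Its off-diagonal part has mean $O(\sqrt\Xi/n)$. Its diagonal part is controlled by (15) and

$$|\mathbb E\,Y_{bb}Q_{aa}|+\mathbb E|Y_{bb}Y_{aa}Q_{aa}|\le\frac{C\Xi}n\sqrt{\frac{V_S}n},\qquad\mathbb E|Y_{bb}Y_{ab}|\le\frac{C\sqrt\Xi}n .$$

The removed term is $|Y^+_{aa}|^2=|Y_{aa}|^2[1+O(|Y_{bb}|+|Y_{ab}|)]$. These estimates prove (17). The last assertion follows from (18), the pointwise bound preceding it, and the estimate on $\sum|\delta_j|^2$. ∎

**Lemma 2.** *Suppose $V_A+V_B+|U_A|+|U_B|\le\Lambda$ at some stage, with $\Lambda\ge1$. Put $\Xi=\lambda^8\Lambda$ and $n_*=\lambda^{12}\Lambda$. W.o.p., from that stage down to any $n\ge n_*$:*

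- *the hypothesis of Lemma 1 holds;*
- *at most $\lambda^2+C\Xi^2/n$ pairs are postponed;*
- *$U_S$ and $V_S$ change by $O(n_*)$, for a given set $S$ of other indices.*

*Proof.* Stop if the hypothesis fails. For disjoint sets $S$, (9) gives $\sum_S|\kappa_{SA}|\le1+C\sqrt{\Xi/n}$ for all three kinds of coefficient, and likewise for $B$. Any product of steps $1+\mathcal K/n$ with $n\ge n_*$ therefore has $\ell^1$ norm at most $1+C\lambda^{-2}$.

The martingale parts have bounded increments and total conditional variance $O(\lambda\Xi)$. Freedman's inequality [12] bounds them by $\lambda^{3/2}\sqrt\Xi$ w.o.p. Subtracting them leaves the linear recursions (16) and (17), with an extra source $O(\lambda^{3/2}\sqrt\Xi/n)$ per step. As $\sum1/n=O(\lambda)$,

$$V_A+V_B\le C\left(\Lambda+\lambda^{5/2}\sqrt\Xi+\lambda^{-2}\Xi\right),$$

and $|U_A|+|U_B|$ is at most $C\lambda$ times this bound. Both are $o(\Xi)$, so the process does not stop.

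A pair is postponed with probability at most $C/n+C\Xi^2/n^2$. The remaining claims follow from this, Lemma 1 and Freedman's inequality. ∎

We finish a link by joining the last $n_*$ pairs and all postponed pairs, using the rank bound.

### The surface of a long block

**Lemma 3.** *For a complete block of any length $\ell\le N^3$, w.o.p. $|U_{\mathsf L}|+V_{\mathsf L}\le\lambda^*$. The same holds for $\mathsf R$.*

*Proof.* We show inductively that $V_{\mathsf L}\le\Lambda$ and $|U_{\mathsf L}|\le\lambda\Lambda$, where $\Lambda$ is a large power of $\lambda$. Both quantities vanish for one layer.

Attach a new layer on the left. Its half-edges form $\mathsf L$ and $A$, and the old surface is $B$. Initially only $U_B$ and $V_B$ are nonzero. First run the process down to $n=\lceil\sqrt N\rceil$. By Lemma 2, only $O(\lambda^2)$ pairs are postponed. Apart from the $O(\mathcal V)$ in (16), all errors and martingale terms total at most $\lambda^*\sqrt\Lambda$, with an exponent independent of $\Lambda$. The homogeneous recursions for $U$ and $V$ have two further properties.

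*Decay.* By (11), each $a\in A$ sends weight $K|m|^2-O(|Y_{aa}|)$ to $\mathsf L$ at its own site, and $K|m|^2\ge\frac12$. Hence $|\kappa_{AA}|+|\kappa_{BA}|\le\frac12+o(1)$. Also $\kappa_{AB}=\kappa_{BA}$ and $|\kappa_{AB}|+|\kappa_{BB}|\le1+o(1)$. It follows that $|X_A|+\frac34|X_B|$ shrinks by a factor $1-1/(10n)$ or smaller at each step.

*Loss.* Fix a small $s_0>0$, and consider the window in which the revealed fraction of the link lies in $[s_0,2s_0]$. We claim that $\sum_S|\kappa_{SA}|\le1-c$ there. For $\kappa^V$, (11) and (9) give $\sum_j|Y_{ja}|^4\le K|m|^4+\frac14+C|Y_{aa}|$, which suffices.

For $\kappa^U$, suppose two new sites $r,r'$ each have exactly one joined edge, both to the same site. Then $\mathcal G(\delta_r-\delta_{r'})=m(\delta_r-\delta_{r'})$. So $Y_{ja}=Y_{aa}+m^3$ for $a\in A$ at $r$ and $j\in\mathsf L$ at $r'$. Together with (11), this gives

$$\Big|\sum_{j\in\mathsf L}Y_{ja}^2\Big|\le\sum_{j\in\mathsf L}|Y_{ja}|^2-K|m|^2\left(1+|m|^4-|1+m^4|\right)+C|Y_{aa}| .$$

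The subtracted term is at least $c$, because $m^4$ stays away from the positive axis for $E\in I$. For any fixed link, each $r$ belongs to such a pair in the revealed graph with probability at least $c$. Azuma's inequality for the random order gives $cN$ such sites w.o.p., and postponement spoils only $O(\lambda^2)$ of them. This proves the claim.

For small $s_0$, the homogeneous solution keeps $|X_B|$ above half its initial value throughout the window. Its $\ell^1$ norm therefore loses a fixed fraction.

Adding the sources back, decay gives $\mathcal V\le C\Lambda(n/N)^{1/10}+\lambda^*\sqrt\Lambda$. At $n=\lceil\sqrt N\rceil$, decay and loss then give

$$\mathcal V+|U_A|+|U_B|\le\lambda^*\sqrt\Lambda,$$

$$V_{\mathsf L}\le(1-c)\Lambda+\lambda^*\sqrt\Lambda,\qquad|U_{\mathsf L}|\le(1-c)\lambda\Lambda+C\Lambda+\lambda^*\sqrt\Lambda .$$

Restart Lemma 2 from this stage and finish the link. This changes $U_{\mathsf L}$ and $V_{\mathsf L}$ by at most $\lambda^*\sqrt\Lambda$. The induction closes once the exponent of $\Lambda$ is large, and a union bound over the layers ends the proof. ∎

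### Composition of blocks

Consider $A$, $B$ and a bounded number of other disjoint index sets. Put $X_S=\operatorname{Tr}_SZ$ and $W_S=\sum_{j\in S}Z_{jj}^2$. For $S\ne A,B$ we may instead use $X_S=\sum_{j\in S}d_jZ_{jj}-\text{const}$, with $|d_j|\le1$, and omit $W_S$. Given a bound $\|Z\|\le s$ valid at all stages, define

$$\mathcal E=\sum_S\left(|X_S|+\frac{W_S}{\lambda^3s}\right).$$

**Lemma 4.** *Assume the hypothesis of Lemma 2 with $\Lambda=\lambda^*$, and weights compatible on $A\times B$. Joining all of $A$ to $B$ gives*

$$\mathbb E\,\mathcal E_{\rm after}\le(1+C/\lambda)\,\mathcal E_{\rm before}+s\lambda^* .$$

*Proof.* Scale to $s=1$ and stop as in Lemma 2. For a bounded real diagonal $d$, with $Q=YdY^*$,

$$\operatorname{Tr}d(Z^+-Z)=-2\operatorname{Re}\operatorname{Tr}M(YdZ)_{JJ}+\operatorname{Tr}M^*Z_{JJ}MQ_{JJ}.\tag{19}$$

The first term has mean $O(\Xi/n)$ by (18). Insert (15) into the second. Order zero gives $Z_{bb}Q_{aa}+Z_{aa}Q_{bb}$, plus products of two off-diagonal entries. First order contains three factors $\Sigma$, so each monomial has one or three off-diagonal entries. All of these extra terms have mean $O(1/n)$ by (14). Similarly $\mathbb E(Z^+_{aa}-Z_{aa})=O(\Xi/n)$. Thus, with the weights $d_j$ included in $\kappa^Z$ where present,

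$$n\,\mathbb E\Delta X_S=(\mathcal K^ZX)_S+O(\Xi),\qquad n\,\mathbb E|\Delta X_S|^2\le C(W_A+W_B+\Xi).$$

Next, $Z^+_{jj}-Z_{jj}=|Y_{ja}|^2Z_{bb}+|Y_{jb}|^2Z_{aa}+\varrho_j$, where

$$|\varrho_j|\le C\varepsilon(|Y_{ja}|+|Y_{jb}|)+C(|Y_{ja}|+|Z_{ja}|)(|Y_{jb}|+|Z_{jb}|).$$

Hence $\mathbb E\sum_j\varrho_j^2=O(\Xi/n)$. In $\Delta W_S$, the squared increments and the removed entry produce $\mathcal K^VW$, up to $O(\Xi+\sqrt{\Xi(W_A+W_B)})$ after multiplying by $n$. The linear term is twice (19) with $d_j=Z_{jj}$. Using the column sums from Lemma 2, the total $W=\sum_SW_S$ obeys

$$n\,\mathbb E\Delta W\le C\left(\lambda^{-2}W+|X_A|+|X_B|+\lambda^2\Xi\right).$$

Let $\zeta$ and $\omega$ be the maxima over stages of the expectations of $\sum_S|X_S|$ and $W$. Let $\zeta_0,\omega_0$ be their initial values. Sum the last inequality. For $X$, use the linear recursion as in Lemma 2, with Doob's $L^2$ inequality for the martingale part. This gives

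$$\omega\le\omega_0+C(\omega/\lambda+\lambda\zeta+\lambda^3\Xi),\qquad\zeta\le(1+C\lambda^{-2})\zeta_0+C\lambda\Xi+C\lambda^{3/2}\sqrt{\omega+\Xi}.$$

Since $\lambda^{3/2}\sqrt{\omega+\Xi}\le\lambda^{-4}(\omega+\Xi)+\lambda^7$, the claimed bound follows for $\zeta+\lambda^{-3}\omega$. The pairs still unjoined cost $O(n_*)$ in expectation by the rank bound. ∎

Whenever a w.o.p. event fails below, the rank bound limits the error to $O(Ns)$ per link, which is negligible in expectation.

### Ohm's law

Let $\gamma=(1+|m|^2)/(1-|m|^2)$, which tends to $K/(K-1)$ as $\eta\to0$. Choose real functions $u,f$. For a half-edge pointing in direction $e=\pm1$ across a link with midpoint $\xi$, set

$$g=u(\xi),\qquad h=g+\tfrac12e\gamma u'(\xi),\qquad h'=g-\tfrac12e\gamma u'(\xi).\tag{20}$$

On a site $r$ in layer $x_r$, set $h=h'=g=f(x_r)$. These weights are compatible on every link.

For a complete block between $\xi$ and $\xi+\ell$, define the transmission $\mathcal T=\|Y_{\mathsf{RL}}\|_2^2$ and the absorption $\mathcal A_{\mathsf L}=\sum_r\|Y_{r\mathsf L}\|_2^2$. Equations (9) and (13) give

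$$\operatorname{Tr}_{\mathsf L}Z=(h_{\mathsf R}-h_{\mathsf L})\mathcal T-\gamma KNu'(\xi)+\sum_r[f(x_r)-h_{\mathsf L}]\,\|Y_{r\mathsf L}\|_2^2+O(|u'(\xi)U_{\mathsf L}|).\tag{21}$$

Take the *linear weights* $u(x)=f(x)=x$. The choice of $\gamma$ makes $Z_{aa}=0$ for every half-edge of a single layer. A block of length $\ell$ has $s=C\ell$. Bisect it repeatedly, applying Lemmas 3 and 4. There are $O(\lambda)$ levels, so

$$\overline{|X_{\mathsf L}|+|X_{\mathsf R}|}\le\ell\lambda^*,\qquad\overline{W_{\mathsf L}+W_{\mathsf R}}\le\ell^2\lambda^*.\tag{22}$$

Here $h_{\mathsf R}-h_{\mathsf L}=\ell+\gamma$, and (21) becomes

$$\left|\mathcal T-\frac{\gamma KN}{\ell+\gamma}\right|\le C\mathcal A_{\mathsf L}+\mathcal R,\qquad\overline{\mathcal R}\le\lambda^*.\tag{23}$$

*Proof of Theorem 2.* For a fixed graph, $\mathcal G\Gamma_{\mathsf L}$ continues meromorphically through $E$. Its squared norm is $O(1/\eta)$ by (9), so it has no pole at $E$. Hence $\mathcal A_{\mathsf L}\to0$ as $\eta\to0$. Since $G(E)=\lim_{\eta\to0}4(\operatorname{Im}m)^2|1-m^2|^{-2}\mathcal T$, (23) gives (6). ∎

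### Absorption from the sum rule

Now let $\eta\to0$, with $N\sqrt\eta$ exceeding a sufficiently large power of $\lambda$. Put $\epsilon=\max(\eta^{1/4},1/\lambda)$, and consider complete blocks of length $\ell\asymp\epsilon/\sqrt\eta$. Then $\ell\to\infty$ and $N\ell\eta\gg\lambda^*$. The symbols $\langle\cdot\rangle$, $O_P$ and $o_P$ refer to the random graph together with a uniform energy $E\in I$.

**Lemma 5.** *With $\mathcal A_0=2KN\ell\eta/v(E)$, we have $\langle|\mathcal A_{\mathsf L}-\mathcal A_0|\rangle=o(N\ell\eta)$. The same holds for $\mathsf R$.*

*Proof.* We bound the intensity on each link from below, and then show that these bounds exhaust (8).

Put $n_p=\lceil N\sqrt\eta\rceil$. By (8) and (10), the absorption is $O_P(\epsilon n_p)$ whenever the set of joined edges does not depend on $E$.

Number the layers $1,\dots,\ell$, fix a link $(x,x+1)$, and complete the sub-blocks on either side. All estimates will be uniform in $x$. Reveal the first $n_p$ edges of the link and leave their half-edges $\mathsf P$ open as probes. On each side, $\mathsf P$ is a uniformly random subset. Lemma 3 and Chebyshev's inequality therefore give the hypothesis of Lemma 4 for the remaining sets $A,B$, with probability $1-o(1)$. Also $\|Y_{\mathsf{PP}}\|_2^2=O_P(n_p^2/N+\lambda^*)=o_P(n_p)$. Now join $A$ to $B$, following two flux forms.

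*Little flux returns to the probes.* Take $h=-1$ on $\mathsf P$, together with the initial ratios

$$h_{\mathsf L}=\frac{\|Y_{\mathsf PA}\|_2^2}{\|Y_{\mathsf LA}\|_2^2},\qquad h_{\mathsf R}=\frac{\|Y_{\mathsf PB}\|_2^2}{\|Y_{\mathsf RB}\|_2^2}.$$

All other weights are zero. The numerators are $O(n_p)$. By (23), the denominators exceed $cn_p/\epsilon$ with probability $1-o(1)$. Initially $X_A=X_B=0$ and $W_A+W_B=O(n_p)$. Lemma 4 shows that

$$\operatorname{Tr}_{\mathsf P}Z=-\|Y_{\mathsf{PP}}\|_2^2+O_P(\epsilon n_p)$$

changes by $o_P(n_p)$. So $\|Y_{\mathsf{PP}}\|_2^2=o_P(n_p)$ after the joining too. By (9),

$$\|Y_{\mathsf{LP}}\|_2^2+\|Y_{\mathsf{RP}}\|_2^2=2n_p+o_P(n_p).$$

*The flux divides linearly.* Take the linear weights. By (22) and Cauchy–Schwarz, $X_{\mathsf P},X_A,X_B$ start at $O_P(\ell\lambda^*\sqrt{n_p})$. Lemma 4 and (13) give

$$-x\|Y_{\mathsf{LP}}\|_2^2+(\ell-x)\|Y_{\mathsf{RP}}\|_2^2=o_P(\ell n_p).$$

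Therefore $\|Y_{\mathsf{PL}}\|_2^2=2n_p(1-x/\ell)+o_P(n_p)$.

*Closing the probes.* Let $\Phi=-(\Sigma+Y_{\mathsf{PP}})^{-1}Y_{\mathsf{PL}}$. Pairing $Y_{\mathsf{PL}}=-(\Sigma+Y_{\mathsf{PP}})\Phi$ with $Y_{\mathsf{PL}}$ gives

$$\|Y_{\mathsf{PL}}\|_2^2\le\left(\|Y_{\mathsf{PL}}\|_2+C\|Y_{\mathsf{PP}}\|_2\right)\|\Phi\|_2 .$$

Hence $\|\Phi\|_2\ge\|Y_{\mathsf{PL}}\|_2-C\|Y_{\mathsf{PP}}\|_2$.

Let $\psi^j=\mathcal G\Gamma e_j$ in the complete block. By the resolvent identity, $\Phi_{aj}=-(m\psi^j_r+\psi^j_{r'})$ when $a$ is the half-edge at $r$ of the edge $rr'$. Let $\mathcal B_x$ be the sum of $|m\psi^j_r+\psi^j_{r'}|^2$ over $j\in\mathsf L$ and over all oriented edges of the link.

Given the complete block, the probe edges are uniformly chosen. So $\mathcal B_x/KN$ is the conditional mean of $\|\Phi\|_2^2/n_p$, and Jensen's inequality gives

$$\left\langle\left[2(1-x/\ell)-\mathcal B_x/KN\right]_+\right\rangle\to0 .$$

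*Summing over links.* The equation for $\psi^j$, with (9) controlling the boundary terms, gives

$$\sum_x\mathcal B_x=\left[2K(1+|m|^2)+2E\operatorname{Re}m\right]\sum_{j\in\mathsf L}\|\psi^j\|^2+O(N).$$

The bracket tends to $(4K^2-E^2)/q$. Thus $\mathcal A_{\mathsf L}=(2\eta/v)(1+o(1))\left[\sum_x\mathcal B_x+O(N)\right]$, and $\langle[1-\mathcal A_{\mathsf L}/\mathcal A_0]_+\rangle\to0$. The same holds for $\mathsf R$.

On the other hand, (8) and (10) give, for every graph,

$$\int_I\rho\,\frac{\mathcal A_{\mathsf L}+\mathcal A_{\mathsf R}}{2\mathcal A_0}\,dE\le1+o(1).$$

Apply both bounds on larger sets $I'\supset I$ with $\int_{I'}\rho$ arbitrarily close to $1$. The positive part of $\mathcal A_{\mathsf L}/\mathcal A_0-1$ must then also vanish in mean. ∎

### From the resolvent to the wavepacket

Let $k\ne0$ be an allowed wavenumber with $k^2=O(\eta)$, so that $L_x\gg\ell$. Cut the ring into blocks as in Lemma 5. In (20) take $f(x)=\cos kx$ or $\sin kx$, and

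$$u=\theta f,\qquad\theta=\left[1+\frac{D(E)k^2}{4\eta}\right]^{-1}.$$

These weights allow $s=C$. In one block $k\ell=O(\epsilon)$, and

$$h_{\mathsf R}-h_{\mathsf L}=(\ell+\gamma)u'(\xi)+\tfrac12\ell^2u''(\xi)+O(k^2\ell+|k|^3\ell^3).$$

Insert this, (23) and Lemma 5 into (21). In mean,

$$\operatorname{Tr}_{\mathsf L}Z=KN\ell f(\xi)\left[-\tfrac12\gamma k^2\theta+(1-\theta)\frac{2\eta}v\right]+o(N\ell\eta).$$

The bracket is $o(\eta)$, by the choice of $\theta$ and because $\gamma v\to D$. By (13), $W_{\mathsf L}\le C(k^2N+k^2\ell^2\mathcal T+\mathcal A_{\mathsf L})$, which has mean $O(N\ell\eta)$. The same estimates hold for $\mathsf R$. For the sites, (13), (10) and Lemma 5 give

$$X_{\rm sites}:=\sum_rf(x_r)Z_{rr}+2(1-\theta)f(\xi)^2\mathcal A_0=o(N\ell\eta)$$

in mean. Each block therefore has $\langle\mathcal E\rangle=o(N\ell\eta)$.

Merge the blocks pairwise in $O(\lambda)$ levels, and finally join the two ends. The sum of the $X_{\rm sites}$ serves as the site variable at each merger. By Lemmas 3 and 4, the total mean error is $o(NL_x\eta)+\lambda^*L_x/\ell=o(NL_x\eta)$.

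No trees remain, so $\mathcal G=(H-z)^{-1}$. Adding the results for the two choices of $f$ and using (13),

$$\left\langle\left|\frac\eta{\pi NL_x}\sum_{r,r'}\left[1-\cos k(x_r-x_{r'})\right]|\mathcal G_{rr'}|^2-\rho(1-\theta)\right|\right\rangle\to0.\tag{24}$$

The first term in (24) is at most $2\operatorname{Tr}\operatorname{Im}\mathcal G/(\pi NL_x)$ at every energy. The switching bound shows that the mean number of cycles of any fixed length is $O(L_x)$. The mean density of states therefore converges weakly to $\rho$ [11]. Enlarging $I$, we may integrate (24) over all energies.

*Proof of Theorem 1.* The case $k=0$ is trivial. Otherwise let $\phi(t)=\sum_xe^{ikx}\Pi(x,t)$. Since $H$ is real,

$$\phi(t\tau)=\frac1{NL_x}\sum_{\alpha,\alpha'}\left|\langle\psi_\alpha|e^{ikx}|\psi_{\alpha'}\rangle\right|^2\cos\left[(E_\alpha-E_{\alpha'})t\tau\right].$$

As a function of $\tau$, this is the characteristic function of a symmetric probability measure $\nu_N$. Fix $p>0$ and put $\eta=p/2t$. Plancherel's theorem and (24) give, in probability,

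$$\int\frac{p^2\,d\nu_N(\omega)}{p^2+\omega^2}=\int_0^\infty pe^{-p\tau}\phi(t\tau)\,d\tau\longrightarrow\int dE\,\rho(E)\,\frac p{p+D(E)\kappa^2/2}.\tag{25}$$

Every subsequence has a further subsequence along which (25) holds almost surely for all rational $p>0$. The limit tends to $1$ as $p\to\infty$, so the $\nu_N$ are tight. These transforms determine a symmetric measure. Hence $\nu_N$ converges weakly to the $\rho$-mixture of Cauchy laws of widths $D(E)\kappa^2/2$. Evaluating characteristic functions at $\tau=1$ gives (3). ∎

*Proof of Theorem 3.* Take $t=\kappa^2/k^2$ with $\kappa$ fixed. The left side of (7) is at most $\nu_N(\{0\})$, which is bounded by the left side of (25) at $p=1$. The right side of (25) tends to zero as $\kappa\to\infty$. ∎
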